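\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newenvironment{proof}{{\noindent\bf Proof.}}{\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\Punkt}{\nopagebreak\hspace*{\fill}$\Box$\medskip}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cg}{{\mathfrak g}}
\newcommand{\ch}{{\mathfrak h}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\wh}{\widehat}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}

\begin{document}
\begin{center}
{\Large\bf The holomorphic automorphism group of {\boldmath$\C^n$}\\[2mm] is a Lie group}
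\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We prove that $\Aut(\C^n)$, with the compact-open topology, is a real Fr\'echet--Lie group. For $n\geq2$, its Lie algebra consists of all holomorphic vector fields, complete or not. Corresponding results hold for the volume-preserving and the symplectic automorphisms, and for a large class of closed subgroups invariant under dilations. In particular, some classical transformation groups are Fr\'echet--Lie groups without an exponential function.
\end{abstract}
{\bf Classification:} 22E65 (primary); 32M17, 58B10, 58D05 (secondary)

\section*{Introduction and statement of the main results}

A basic task of infinite-dimensional Lie theory is to decide which transformation groups are Lie groups. The known constructions for diffeomorphism groups rely on compactness or on decay at infinity. Gl\"ockner and Neeb \cite{GN} treat the diffeomorphisms of a compact convex set which fix its boundary, using $\phi\mapsto\phi-\id$ as a global chart. Polytopes and locally polyhedral manifolds followed in \cite{Glo} and \cite{Jak}. In all these cases, a small perturbation of a diffeomorphism is a diffeomorphism, and every element of the Lie algebra has a global flow.

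Both properties fail for the group $\Aut(\C^n)$ of holomorphic automorphisms of $\C^n$, $n\geq 2$, which is the central object of Anders\'en--Lempert theory (see \cite{AL}, \cite{FR} and the survey \cite{FK}). Arbitrarily close to the identity, there are non-injective entire maps, and injective ones which are not surjective (Fatou--Bieberbach maps). Most familiar vector fields are incomplete, and no cut-off functions are available. Lie group structures are known on groups of germs of biholomorphic maps \cite{Pis} and on certain groups of holomorphic maps from Stein manifolds to Lie groups \cite{NW}. To our knowledge, none has been found on $\Aut(\C^n)$.

Let $\cO$ be the Fr\'echet space of entire maps $\C^n\to\C^n$, which we also regard as vector fields. Let $\Aff(\C^n)$ be the complex affine group. Lie groups are real Lie groups in the sense of \cite{Mil}, \cite{GN}.\\[4mm]
{\bf Theorem A.} \emph{For $n\geq2$, the group $\Aut(\C^n)$ with the compact-open topology is a Fr\'echet--Lie group. Its Lie algebra is $\cO$, with the negative of the usual bracket. As a manifold, it is the product of $\Aff(\C^n)$ and a Fr\'echet space. A map $\gamma$ from a Fr\'echet manifold $M$ to $\Aut(\C^n)$ is smooth if and only if $(m,z)\mapsto\gamma(m)(z)$ is smooth on $M\times\C^n$.}\\[4mm]
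The last property determines the manifold structure. It identifies smooth actions by holomorphic automorphisms with smooth homomorphisms to $\Aut(\C^n)$. We deduce Theorem A from a more general result. Write
\[
(\delta_tg)(z):=t^{-1}g(tz)\quad\mbox{for $t>0$.}
\]
{\bf Theorem B.} \emph{Let $G\sub\Aut(\C^n)$ be a closed subgroup which, together with each element $g$, contains the translation by $g(0)$ and all $\delta_tg$, $t>0$. Then $G$, with the compact-open topology, is a Fr\'echet--Lie group, diffeomorphic to the product of $G\cap\Aff(\C^n)$ and a Fr\'echet space. Smooth maps to $G$ are characterized as in Theorem A. The initial velocities of the smooth curves in $G$ starting at $\id$ form a closed real subspace $\cg\sub\cO$, and this is the Lie algebra of $G$.}\\[4mm]
The theorem applies to the stabilizer of any tensor field with constant coefficients. It also applies to the automorphisms which fix $0$ and preserve a closed cone, and to those commuting with complex conjugation. We record the classical cases.\\[4mm]
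{\bf Corollary C.} \emph{Let $n\geq 2$. The volume-preserving automorphisms of $\C^n$ and, for even $n$, the symplectic automorphisms form Fr\'echet--Lie groups. Their Lie algebras consist of all divergence-free, resp., all Hamiltonian holomorphic vector fields. Neither these groups nor $\Aut(\C^n)$ have an exponential function, so that none of them is regular. Moreover, $\Aut(\C^n)$ is homeomorphic to ${\rm U}(n)\times\ell^2$.}\\[4mm]
Whether every Lie group modelled on a complete space is regular, or at least has an exponential function, is a question going back to Milnor (see \cite{Mil}, \cite{Nee} and the introduction of \cite{Book}). Han and Saluta \cite{HS} recently answered it in the negative, starting from a graded nil algebra and the non-metrizable model space $\C^{(\N)}$. Corollary C shows that the phenomenon occurs for classical groups modelled on nuclear Fr\'echet spaces.

The chart is built as follows. We read the Taylor series of $f$ in longer and longer blocks. After each block we choose an automorphism $\phi_l$ with the jet read so far. The next block of coordinates is the error made in predicting the next part of the series from $\phi_l$. Everything must be arranged so that the errors form an entire series precisely when $f$ is an automorphism.

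The main difficulty is surjectivity. An infinite composition of automorphisms ever closer to the identity can converge to a Fatou--Bieberbach map; this is the push-out phenomenon of Dixon and Esterle \cite{DE}. We therefore correct $\phi_l$ and $\phi_l^{-1}$ alternately, in varying coordinate systems. These are selected by a smooth version of the finite injury priority method of Friedberg and Muchnik from recursion theory (see \cite[Chapter VII]{Soa}). The approximation tool, Lemma~\ref{approx}, adapts the method of \cite{AL} and \cite{FR}; compare \cite{Kut} for parameters and \cite{Ugo} for parametric jet interpolation.

Our charts are smooth, but not holomorphic. We do not know whether $\Aut(\C^n)$ is a complex Lie group.

\section{Preliminaries and notation}

We write $B_r\sub\C^n$ for the open euclidean ball of radius $r$ around $0$. Juxtaposition of maps denotes composition.

\begin{numba}\label{curves}
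A map between Fr\'echet manifolds is smooth if and only if it takes smooth curves to smooth curves (see \cite[Sections 3 and 4]{KM} and \cite{Book}). A map from a finite-dimensional manifold to $\Aut(\C^n)$ is called \emph{smooth} if it is smooth as a map to $\cO$. Products and inverses of such maps are smooth.

The compact-open topology makes $\Aut(\C^n)$ a topological group \cite{Are}. By Montel's Theorem, a subset is relatively compact if and only if its elements and their inverses are uniformly bounded on each ball.
\end{numba}

\begin{numba}
A \emph{field} is a formal series $v=\sum_{j\geq2}v_{(j)}$, where $v_{(j)}\colon\C^n\to\C^n$ is a homogeneous polynomial of degree $j$. A \emph{formal map} is a series $\id+v$. The formal maps constitute a group. We write $T_Ju$ for the Taylor polynomial of degree $J$, and $u\equiv_Ju'$ if $T_Ju=T_Ju'$. For a formal map $u$, we let $\delta_0u:=\id$. Put
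\[
\|u\|_r:=r^{-1}\sup_{B_r}|u|,\qquad q_r(u):=c_nr^{-2}\int_{B_2}|u(rz)|^2\,dz,
\]
with value $\infty$ in case of divergence. The constant $c_n$ is chosen such that
\[
\|u\|_r^2\leq q_r(u)\leq C_n\|u\|_{2r}^2
\]
for some $C_n$. Homogeneous parts of different degrees are orthogonal for $q_r$, and $\|u_{(j)}\|_r\leq\|u\|_r$. For a field, $q_r(v)$ increases with $r$, and $\|v\|_{\theta r}\leq\theta\|v\|_r$ for $0<\theta\leq1$.
\end{numba}

\begin{numba}\label{rules}
For a formal map $u$, let $[u]_r:=\sup_{B_r}\|u'-{\bf 1}\|_{op}$. Then $\|u-\id\|_r\leq[u]_r$ and $[\delta_\theta u]_r\leq[u]_r$ for $\theta\in[0,1]$. By the Chain Rule,
\[
1+[uw]_r\leq(1+[u]_s)(1+[w]_r)\quad\mbox{if $s\geq(1+[w]_r)r$.}
\]
If $[u]_r\leq\ve\leq\frac12$, then $u$ is injective on $B_r$. It maps each ball of centre $z$ and radius $d$ in $B_r$ onto a set containing the ball of centre $u(z)$ and radius $(1-\ve)d$. Hence $[u^{-1}]_{(1-\ve)r}\leq2\ve$.
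\end{numba}

\begin{numba}\label{YZ}
To a formal map $u$, we associate the field $Y(u)$ determined by
\[
Y(u)(u(z))=u'(z)z-u(z).
\]
Then $Y(\delta_tu)=\delta_tY(u)$, and $Y(u)_{(j)}$ is the sum of $(j-1)u_{(j)}$ and a polynomial in the lower coefficients of $u$. Thus $Y$ is a bijection from formal maps to fields, and likewise for their jets. We denote its inverse by $Z$. The derivative of $Y$ at $\id$ is the operator $D$ which multiplies $v_{(j)}$ by $j-1$.

With $v^t:=\sum_jt^{j-2}v_{(j)}$, we have $\frac{\partial}{\partial t}\delta_tu=Y(u)^t\circ\delta_tu$. For a convergent field $v$, the germ $Z(v)$ is the time-one map of the differential equation
\begin{equation}\label{ode}
w'(t)=v^t(w(t)),\qquad w(0)=z.
\end{equation}
We write $Z(v)(z):=w(1)$ whenever the solution exists on $[0,1]$. If $\|v\|_r\leq\frac14$, then $|v^t|\leq r/4$ on $B_r$ for $t\in[0,1]$. In this case, solutions starting in $B_{r/2}$ stay in $B_r$.
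\end{numba}

\begin{numba}\label{cauchy}
Let $E_r$ be the Banach space of fields with $\|v\|_r<\infty$. Identifying $\id+v$ with $v$, regard inversion, composition, $Y$, $Z$ and $T_J$ as operations on fields. By the preceding estimates, there is an absolute constant $c_1\geq2$ such that each of them maps arguments in the closed unit ball of $E_r$ to the closed unit ball of $E_{r/c_1}$. These maps are bounded and coefficientwise polynomial, hence holomorphic on the open ball. By Cauchy's estimates, their derivatives of any given order are bounded on the ball of radius $\frac12$, independently of $r$ and $J$. We put
\[
c_0:=16c_1^2,\qquad c:=c_0^7.
\]
\end{numba}

\section{Auxiliary results}

Until the proof of Theorem B, we fix a closed subgroup $H\sub\Aut(\C^n)$ such that $h(0)=0$, $h'(0)={\bf 1}$ and $\delta_th\in H$ for all $h\in H$ and $t>0$. The initial velocities of the smooth curves in $H$ starting at $\id$ form a real vector space, invariant under all $\delta_t$. Let $\ch\sub\cO$ be its closure.

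If $v\in\ch$, then $v_{(2)}=\lim_{t\to0}t^{-1}\delta_tv\in\ch$, and inductively all $v_{(j)}\in\ch$. Let $\wh{\ch}$ be the space of fields whose homogeneous parts lie in $\ch$, and put $\ch_J:=T_J\ch$. Then $\ch$ consists of the entire elements of $\wh{\ch}$. Moreover, $Y(H)\sub\ch$, as $Y(h)$ is the velocity of $t\mapsto(\delta_{\exp(t)}h)h^{-1}$.

Given $J$, approximate the vectors $b_1,\ldots,b_N$ of a basis of $\ch_J$ by velocities of curves $\gamma_1,\ldots,\gamma_N$ in $H$. We obtain a smooth map
\begin{equation}\label{emap}
e\colon\ch_J\to H,\qquad \textstyle e(\sum t_ib_i):=\gamma_1(t_1)\cdots\gamma_N(t_N),
\end{equation}
with $e(0)=\id$. Its derivative $A\colon\ch_J\to\cO$ at $0$ can be made as close to the inclusion as we wish.

\begin{la}\label{section}
There is a smooth map $s\colon\ch_J\to H$ with $s(0)=\id$ and $T_JY(s(v))=v$ for all $v$.
\end{la}
\begin{proof}
The self-map $T_JYe$ of $\ch_J$ has derivative $T_JDA$ at $0$, which is invertible for $A$ close to the inclusion. This gives a map $s_0$ as required near $0$. Put $s(v):=\delta_{1/t}s_0(\delta_tv)$ with $t:=t_0/(1+q_1(v))$, for a small constant $t_0>0$.
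\end{proof}

Let $\wh H$ be the group of formal maps each of whose jets is the jet of an element of $H$. By the lemma, $Y\colon\wh H\to\wh{\ch}$ is a bijection.

\begin{la}\label{approx}
For $J\geq2$ and $l\in\N$, there is a smooth map $\Lambda=\Lambda_{J,l}\colon\ch_J\to H$ with $\Lambda(0)=\id$, $\Lambda(v)\equiv_JZ(v)$ for all $v$, and the following property. Endow $\ch_J$ with the norm $\|\cdot\|_{1/l}$. Suppose that $\|v\|_{1/l}\leq l$ and that the solution of {\rm(\ref{ode})} exists on $[0,1]$ and stays in $\overline{B_l}$. Then $\Lambda(v)(z)-Z(v)(z)$ and its derivatives in $v$ up to order $l$ have norm $\leq1/l$.
\end{la}
\begin{proof}
The pairs $(v,z)$ in question form a compact subset of the open set $\Omega\sub\ch_J\times\C^n$ on which $Z(v)(z)$ is defined.

We use the convergence of consistent one-step schemes (see \cite[Section 4.8]{For}). Let $k_\tau$ be a smooth family of self-maps of $\R^m$ with $k_0=\id$ and $\partial_\tau k_\tau|_{\tau=0}=X$. Then the iterates $(k_{1/N})^N$ converge to the time-one map of $X$, locally uniformly on its domain. Applying this to the tangent maps, we see that all derivatives converge as well.

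Take $k_\tau(v,t,w):=(v,t+\tau,e(\tau v^t)(w))$ with $e$ as in (\ref{emap}). The products
\[
e\big(\tfrac1Nv^{(N-1)/N}\big)\cdots e\big(\tfrac1Nv^{0}\big)\in H
\]
then converge to the time-one map of $A(v^t)$. Letting $A$ tend to the inclusion, we find smooth maps $\beta_\nu\colon\ch_J\to H$ with $\beta_\nu(0)=\id$ and $\beta_\nu(v)(z)\to Z(v)(z)$ in $C^\infty(\Omega)$.

Since $\ch_J\times\{0\}\sub\Omega$, the maps $d_\nu(v):=T_JY(\beta_\nu(v)^{-1}Z(v))\in\ch_J$ tend to $0$ in $C^\infty(\ch_J)$. Now $\Lambda(v):=\beta_\nu(v)s(d_\nu(v))$ has the correct jet, and satisfies the estimate if $\nu$ is large.
\end{proof}

\section{Construction of the global chart}\label{secchart}

Fix a smooth function $\eta\colon\R\to[0,1]$ with $\eta=1$ on $]-\infty,1]$ and $\eta=0$ on $[2,\infty[$. For $a,b\in H$ and $\theta\in[0,1]$, let
\[
a\,\#_\theta\,b:=a\,\delta_\theta(a^{-1}b)\in H.
\]
This is a smooth path from $a$ to $b$. Put $\sigma_l:=(-1)^l$, so that $f^{\sigma_l}$ is $f$ or $f^{-1}$.

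We shall choose integers $2\leq J_0<J_1'<J_1<J_2'<\cdots$, depending only on $H$, and abbreviate $P_l:=T_{J_l}$, $P_l':=T_{J_l'}$. To each $f\in\wh H$, we associate polynomials $x_l\in\ch$, automorphisms $\phi_l\in H$ with $\phi_l\equiv_{J_l}f$, and automorphisms $F_l\in H$ called \emph{frames}. We start with
\[
x_0:=P_0Y(f),\qquad\phi_0:=\Lambda_{J_0,1}(x_0),\qquad F_1:=\id.
\]

\begin{numba}\label{step}
(Step $l$). Let $\phi_{l-1}$ and $F_l$ be given, and write $\sigma:=\sigma_l$. The next block of coordinates is
\[
x_l:=P_lY\big((\phi_{l-1}^\sigma F_l)^{-1}f^\sigma F_l\big).
\]
It only involves degrees in $]J_{l-1},J_l]$, and
\begin{equation}\label{rep}
f^\sigma F_l\equiv_{J_l}\phi_{l-1}^\sigma F_l\,Z(x_l).
\end{equation}
Define $\rho_l\in\,]0,l]$ as the unique solution of
\[
q_{\rho_l}(x_{l-1}+P_l'x_l)+\rho_l^2/l^2=1.
\]
It depends smoothly on $x_{l-1}+P'_lx_l$, by the Implicit Function Theorem. Note that $\|x_{l-1}\|_{\rho_l}\leq1$ and $\|P_l'x_l\|_{\rho_l}\leq1$.

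The automorphism
\[
\xi_l:=\Lambda_{J_l',l}(P_l'Y(f))\equiv_{J_l'}f
\]
is a fresh guess for $f$, made without regard to $\phi_{l-1}$. We accept it only if it passes a test. For $S\in H$, $\varsigma=\pm1$ and $r>0$, let
\begin{equation}\label{chi}
\chi_l(S,\varsigma,r):=\phi_{l-1}^\varsigma S\,\delta_\lambda u,\qquad
u:=(\phi_{l-1}^\varsigma S)^{-1}\xi_l^\varsigma S,\qquad\lambda:=\eta(q_r(u-P_l'u)).
\end{equation}
Thus $\chi_l(S,\varsigma,r)=\xi_l^\varsigma S$ if $\lambda=1$, while $\lambda>0$ implies $\|u-P_l'u\|_r\leq2$. Finally, put $\psi_l:=\chi_l(F_l,\sigma,\rho_l)$ and define $\phi_l$ by
\begin{equation}\label{phi}
\phi_l^\sigma F_l=\psi_l\,\Lambda_{J_l,l}\big(P_lY(\psi_l^{-1}f^\sigma F_l)\big).
\end{equation}
Then $\phi_l\equiv_{J_l}f$.
\end{numba}

\begin{numba}\label{frames}
(The frame $F_{k+1}$). At each \emph{time} $k\geq1$, we define automorphisms $S_i\in H$ and numbers $R_i$, $\tau_i$ by recursion on the \emph{level} $i\geq0$. We write $S_i(k)$ etc.\ if the time matters. Start with $S_0:=\id$, $R_{-1}:=1$ and $\tau_{-1}:=0$. Given $S_i$, put
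\begin{align*}
R_i&:=4R_{i-1}+2(i+1)\big(1+q_{i+1}(S_i^{-1})\big),\\
\tau_i&:=\tau_{i-1}+8+\sum_{l=1}^k\Big(1-\prod_{j=l}^k\big(1-\eta(\rho_j/(4cR_i))\big)\Big),\\
N_l&:=\chi_l(S_i,\sigma_i,2R_i)\qquad(1\leq l\leq k).
\end{align*}
If $\tau_i\geq k$, let $S_{i+1}:=N_k$. Otherwise, let
\[
S_{i+1}:=N_p\,\#_\theta\,N_{p+1}\quad\mbox{with $p:=\fl{\tau_i}$, $\theta:=\eta(2+p-\tau_i)$.}
\]
Note that $S_i^{-1}(B_{i+1})\cup B_{i+1}\sub B_{R_i}$ and $R_i\geq2(i+1)$. The sum defining $\tau_i$ is at least the last index $j\leq k$ with $\rho_j\leq4cR_i$. Trailing indices with $\rho_j\geq8cR_i$ do not affect it.

Let $j\geq 0$ be the least integer with $j\equiv k+1\pmod2$ and $\tau_{j+1}>k+2$. We define
\begin{equation}\label{frame}
F_{k+1}:=S_j\,\#_\theta\,S_{j+2}\quad\mbox{with $\theta:=\eta(\tau_{j+1}-k-1)$.}
\end{equation}
Call level $i$ \emph{ready} at time $k$ if $\tau_i(k)<k+3$. Then $\theta=0$ in (\ref{frame}) unless level $j+1$ is ready.
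\end{numba}

Informally, level $i$ is responsible for the convergence of $\phi_l^{\sigma_i}$ on $S_i(B_{R_i})$. A block which is large at radius $4cR_i$ increases $\tau_i$ and thereby disturbs all higher levels. The point is that $R_i$ only depends on the lower levels.

Since $\eta$ is flat at $1$ and $2$ and $\tau_{i+1}\geq\tau_i+8$, the case distinctions in \ref{frames} do not affect smoothness. By induction, $\psi_l$, $S_i(l)$ and $F_{l+1}$ are smooth functions of $P_l'Y(f)$, and $\phi_l$ is a smooth function of $P_lY(f)$. Define
\[
\Psi\colon\wh H\to\wh{\ch},\qquad\Psi(f):=\sum_{l\geq0}x_l.
\]
Solving (\ref{rep}) for the jet of $f$, we see by induction that $T_JY(f)\mapsto T_J\Psi(f)$ is a diffeomorphism of $\ch_J$ for each $J$. In particular, $\Psi$ is a bijection.

\begin{numba}\label{choice}
(Choice of the degrees). Put $\ve_l:=2^{-l-20}$. Call a formal map $u$ \emph{$(l,r)$-small} if $u\equiv_{J_{l-1}}\id$ and $[u]_r\leq\ve_l$. The degrees are chosen in increasing order, each so large that the following conditions hold.
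\begin{itemize}
\item[(J1)] If $u\equiv_{J_{l-1}}\id$, $\|u\|_r\leq100$ and $r'\leq(1-2^{-l-7})r$, then $u$ and all its Taylor polynomials are $(l,r')$-small.
\item[(J2)] Let $K_l$ be a bound on $B_l$ for all maps $S^{-1}\phi_{l-1}^{\pm1}$. Here $S$ is $\id$, $F_l$ or one of the $S_i(k)$ with $i\leq l$ and $k<l$, and $f$ is subject to $\|P_{l-1}Y(f)\|_1\leq l$. We require that $\|u\|_{4r}\leq K_l$ implies $q_r(u-P_l'u)\leq1$.
\item[(J3)] Regard $\phi_{l-1}$, $\psi_l$, $F_l$ and $F_{l+1}$, restricted to $B_1$, once as functions of $P_l'Y(f)$ and once as functions of $P_l'\Psi(f)$. Let $M_l\geq1$ bound their derivatives up to order $l$ on the ball of radius $l$ in $(\ch_{J_l'},\|\cdot\|_1)$. We require $M_l^l\leq2^{J_l}$.
\end{itemize}
By Cauchy's estimates, (J1) holds for large $J_{l-1}$ and (J2) for large $J_l'$. There is no circularity, since $K_l$ is known before $J_l'$ is chosen, and $M_l$ before $J_l$ is chosen.
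\end{numba}

\section{Stability of the frames}

In this section, $f\in\wh H$ is arbitrary. From \ref{cauchy}, (J1) and Lemma~\ref{approx}, we obtain the following rules.

\begin{numba}\label{small}
If $u$ and $w$ are $(l,r)$-small, then $u^{-1}$ and $uw$ are $(l,r/c_0)$-small. So is $Z(v)$, if $v\equiv_{J_{l-1}}0$ and $\|v\|_r\leq1$.

If also $u\in\wh H$ and $c_0\leq r\leq l$, then $\Lambda_{J_l,l}(P_lY(u))$ is $(l,r/c_0)$-small. Indeed, $v:=P_lY(u)$ satisfies $\|v\|_{4r/c_0}\leq\frac14$. By \ref{YZ} and Lemma~\ref{approx}, $\|\Lambda_{J_l,l}(v)\|_{2r/c_0}\leq4$, and (J1) applies.
\end{numba}

Define $e_l\in H$ by $\phi_l^{\sigma_l}F_l=\phi_{l-1}^{\sigma_l}F_l\,e_l$.

\begin{la}\label{onestep}
Let $c\leq r\leq\rho_l$, and let $u$, $\lambda$ be as in {\rm(\ref{chi})} for $\psi_l$.
\begin{itemize}
\item[\rm(a)] The maps $Z(P_l'x_l)^{\pm1}$ and $\delta_\lambda u$ are $(l,r/c)$-small. If $q_r(u-P_l'u)\leq2$, then so is $u$.
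\item[\rm(b)] If also $r\leq\rho_{l+1}$, then $e_l^{\pm1}$ are $(l,r/c)$-small.
\end{itemize}
\end{la}
\begin{proof}
By \ref{small}, $Z(P_l'x_l)$ is $(l,r/c_0)$-small. By (\ref{rep}), it has the Taylor polynomial $P_l'u$, whence $\|P_l'u\|_{r/(2c_0)}\leq2$ by (J1). If $q_r(u-P_l'u)\leq2$, then (J1) shows that $u$ is $(l,r/c_0^2)$-small. This applies whenever $\lambda>0$, and $\delta_\lambda u=\id$ otherwise. So (a) holds.

In (b), we have $\|x_l\|_r\leq1$ and
\[
e_l=\delta_\lambda u\;\Lambda_{J_l,l}\big(P_lY((\delta_\lambda u)^{-1}Z(x_l))\big).
\]
Five further applications of \ref{small} give the assertion.
\end{proof}

\begin{la}\label{const}
Let level $i$ be ready at time $k$, and put $k_0:=\fl{\tau_i(k)}-7$. Then $1\leq k_0\leq k-5$, $\tau_{i-1}(k)\leq k_0$, and $\rho_l>4cR_i(k)$ for $k_0<l\leq k$. For $k_0\leq k'\leq k$, the objects $S_i$, $R_i$, $\tau_{i-1}$ are the same at the times $k'$ and $k$, and $\tau_i(k')\leq\tau_i(k)$.
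\end{la}
\begin{proof}
Let $l^*\leq k$ be the last index with $\rho_{l^*}\leq4cR_i(k)$, or $0$ if there is none. Then $k_0>\tau_i(k)-8\geq\tau_{i-1}(k)+l^*$, which gives the first assertions.

Let $j<i$, and suppose that $S_j$, $R_j$, $\tau_{j-1}$ agree at the times $k'$ and $k$. For $k_0<l\leq k$, we have $\rho_l>4cR_i(k)\geq8cR_j$. So $\tau_j$ agrees at both times. As $\tau_j\leq k_0\leq k'$, also $S_{j+1}$ and $R_{j+1}$ agree. By induction, we reach level $i$. For fixed $R_i$, the sum defining $\tau_i$ increases with the time.
\end{proof}

The next proposition is the core of the proof. Congruences between times and levels are modulo $2$.

\begin{prop}\label{core}
Consider the objects at time $k$ and a level $i$. Put $\sigma:=\sigma_i$ and $r_s:=(1+2^{-s})R_i$.
\begin{itemize}
\item[\rm(a)] If $\fl{\tau_i}\leq l<k$, then $u_l:=(\phi_{l-1}^\sigma S_i)^{-1}\phi_l^\sigma S_i$ is $(l,r_l)$-small.
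\item[\rm(b)] Suppose that $\tau_i\leq k$, or that level $i$ is ready and $k\equiv i$. Then the map $\mu_i:=S_{i+1}^{-1}\phi_{k-1}^\sigma S_i$ satisfies $[\mu_i]_{r_{k+1/2}}\leq2^{-i-10}$.
\item[\rm(c)] If $k+1\equiv i$ and $\tau_{i-1}\leq k+2$, then $[F_{k+1}^{-1}S_i]_{r_{k+1/2}}\leq2^{-8}$.
\end{itemize}
\end{prop}
\begin{proof}
We use induction on $k$, for all levels at once. Note that
\begin{equation}\label{room}
r_{s+1/8}\leq(1-2^{-l-7})\,r_s\quad\mbox{for $0\leq s\leq l+2$.}
\end{equation}
This leaves room for an application of (J1), and for displacements of relative size $100\ve_l$.

For (a) and (b), we may assume that level $i$ is ready. Call a step $l\leq k$ \emph{clean} if $l\geq\fl{\tau_i}$, or if $l\geq\fl{\tau_i}-2$ and $l\equiv i$. By Lemma~\ref{const}, for clean $l$ the objects $S_i$ and $R_i$ are the same at the times $l-1$ and $k$. Moreover, $\rho_l>4cR_i$, and $\rho_{l+1}>4cR_i$ if $l<k$. Put
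\[
\nu_l:=F_l^{-1}S_i\;\mbox{ if $l\equiv i$},\qquad\nu_l:=F_l^{-1}\phi_{l-1}^\sigma S_i\;\mbox{ if $l\not\equiv i$.}
\]
The definition of $e_l$ and (\ref{rep}) give
\begin{equation}\label{conj}
u_l=\nu_l^{-1}e_l^{\pm1}\nu_l,\qquad
(\phi_{l-1}^\sigma S_i)^{-1}\xi_l^\sigma S_i\equiv_{J_l'}\nu_l^{-1}Z(P_l'x_l)^{\pm1}\nu_l,
\end{equation}
with the upper sign if and only if $l\equiv i$. Write $N_l=\phi_{l-1}^\sigma S_i\,v_l$. We claim that for clean~$l$:
\begin{itemize}
\item[(i)] $[\nu_l]_{r_{l-1/4}}\leq\frac12$;
\item[(ii)] $v_l$ is $(l,r_{l+1/4})$-small, and $u_l$ is $(l,r_l)$-small if $l<k$.
\end{itemize}

\emph{Proof that {\rm(i)} implies {\rm(ii)}.} Let $w$ be $(l,4R_i)$-small. Then $\nu_l$ maps $B_{r_{l-1/4}}$ into $B_{3R_i}$, where $w$ moves points by at most $3R_i\ve_l$. By \ref{rules} and (\ref{room}), the map $\nu_l^{-1}w\nu_l$ takes $B_{r_{l-1/8}}$ into $B_{r_{l-1/4}}$. By (J1), this map and its Taylor polynomials are $(l,r_l)$-small.

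By Lemma~\ref{onestep}, we may take $w=Z(P_l'x_l)^{\pm1}$, and also $w=e_l^{\pm1}$ if $l<k$. In view of (\ref{conj}), the second choice settles $u_l$. The first shows that $\|P_l'u\|_{r_l}\leq2$ for the map $u$ occurring in the definition of $N_l$. Either $v_l=\id$, or $\|u-P_l'u\|_{2R_i}\leq2$. In the latter case, $u$ is $(l,r_{l+1/4})$-small by (J1), and so is $v_l=\delta_\lambda u$.

\emph{Proof of {\rm(i)}.} If $l\equiv i$, then (i) follows from (c) at time $l-1$, since $\tau_{i-1}\leq k_0\leq l-1$.

Now let $l\not\equiv i$. Then $l-1$ is clean and $l-1\equiv i$, so that $u_{l-1}$ is $(l-1,r_{l-1})$-small. Moreover, $\tau_i(l-1)\leq\tau_i(k)<l+1$. At time $l-1$, we can therefore apply (b) to level $i$ and (c) to level $i+1$. With $S_{i+1}$ and $\mu_i$ taken at that time,
\[
\nu_l=(F_l^{-1}S_{i+1})\,\mu_i\,u_{l-1}.
\]
Here $u_{l-1}$ maps $B_{r_{l-1/4}}$ into $B_{r_{l-1/2}}$, which $\mu_i$ maps into $B_{4R_i}\sub B_{R_{i+1}}$. So (i) follows from \ref{rules}. This proves the claim, and with it (a).

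\emph{Proof of {\rm(b)}.} Note that $\tau_i\geq8(i+1)$, whence $k\geq i$. If $\tau_i\geq k$, then step $k$ is clean by hypothesis, and $\mu_i=v_k^{-1}$. Thus $[\mu_i]_{r_{k+1/2}}\leq2\ve_k$.

If $p:=\fl{\tau_i}<k$, then the steps $p,\ldots,k$ are clean, and
\[
\mu_i=(\delta_\theta w)^{-1}\,v_p^{-1}u_pu_{p+1}\cdots u_{k-1}\quad\mbox{with $w:=v_p^{-1}u_pv_{p+1}$.}
\]
Each $u_{l+1}$ maps $B_{r_{l+1}}$ into $B_{r_l}$. By \ref{rules} and (\ref{room}),
\[
[v_p^{-1}u_p\cdots u_{k-1}]_{r_{k+1/2}}\leq5\ve_p,\qquad[w]_{r_{p+5/4}}\leq4\ve_p,\qquad[(\delta_\theta w)^{-1}]_{r_{p+11/8}}\leq8\ve_p.
\]
Since $k+\frac12\geq p+\frac32$, the first map takes $B_{r_{k+1/2}}$ into $B_{r_{p+11/8}}$. Hence $[\mu_i]_{r_{k+1/2}}\leq14\ve_p\leq2^{-i-10}$.

\emph{Proof of {\rm(c)}.} The index $j$ in (\ref{frame}) satisfies $j\geq i$. Since $\mu_{h+1}\mu_h=S_{h+2}^{-1}S_h$ for all $h$, we have
\[
F_{k+1}^{-1}S_i=\delta_\theta(\mu_{j+1}\mu_j)\,\mu_{j-1}\cdots\mu_i.
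\]
The first factor is $\id$ unless level $j+1$ is ready. Among the factors $\mu_h$ which really occur, the one of highest level has $h\equiv k$ and level $h$ ready. For the others, $\tau_h\leq k$. So (b) applies to all of them. Each $\mu_h$ maps the ball on which it is estimated into $B_{R_{h+1}}$. Thus \ref{rules} yields the bound $\prod_{h\geq0}(1+2^{-h-10})-1\leq2^{-8}$.
\end{proof}

\section{The chart is a homeomorphism}\label{sechomeo}

Given $\cK\sub\wh H$, let $\cS_i$ be the set of all $S_i(k)$, for $f\in\cK$ and for those times $k$ at which level $i-1$ is ready. For $i\leq1$, we admit all times.

\begin{la}\label{compact}
If each $\cS_i$ is relatively compact in $H$, then so is the set of all frames $F_l$, for $f\in\cK$ and $l\in\N$.
\end{la}
\begin{proof}
Fix $m\in\N$. Given $k$, choose $i\in\{m,m+1\}$ with $i\equiv k+1$.

If $\tau_{i-1}>k+2$, then (\ref{frame}) expresses $F_{k+1}$ through elements of $\cS_0,\ldots,\cS_i$. These frames form a relatively compact set.

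If $\tau_{i-1}\leq k+2$, then $S_h\in\cS_h$ for all $h\leq i$, so that $R_i$ is bounded independently of $f$ and $k$. By Proposition~\ref{core}\,(c), $F_{k+1}=S_i\nu^{-1}$ with $[\nu]_{R_i}\leq\frac12$. As $\nu^{-1}(B_m)\sub B_{R_i}$ and $S_i^{-1}(B_m)\sub B_{R_i}$, both $F_{k+1}$ and $F_{k+1}^{-1}=\nu S_i^{-1}$ are uniformly bounded on $B_m$. Now apply \ref{curves}.
\end{proof}

\begin{prop}\label{converge}
If $x\in\ch$, then $f:=\Psi^{-1}(x)\in H$ and $\phi_l\to f$. The convergence is uniform for $x$ in a compact subset of $\ch$, and the corresponding frames form a relatively compact set. In particular, $\Psi^{-1}\colon\ch\to H$ is continuous.
\end{prop}
\begin{proof}
Let $x$ range through a compact set. Then $\rho_l\to\infty$ uniformly. We claim that, for each $i$, the objects $S_i$, $R_i$, $\tau_{i-1}$ do not depend on the time $k$ once $k$ exceeds a bound independent of $x$.

This is clear for $i=0$. If it holds for $i$, then the final values of $R_i$ and $\tau_{i-1}$ are continuous in $x$, and hence bounded. So $\rho_l\geq8cR_i$ for all large $l$. Therefore $\tau_i$ is eventually constant, and bounded. Then $S_{i+1}$ and $R_{i+1}$ are eventually constant as well, which proves the claim. In particular, Lemma~\ref{compact} applies.

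Fix $i$, use the final values of $S_i$, $R_i$, $\tau_i$, and choose an integer $p\geq\tau_i$ independent of $x$. By Proposition~\ref{core}\,(a),
\[
\phi_l^{\sigma_i}=\phi_{p-1}^{\sigma_i}S_i\;u_pu_{p+1}\cdots u_l\;S_i^{-1}\qquad(l\geq p),
\]
where $u_l$ is $(l,r_l)$-small. The partial products $u_p\cdots u_l$ have $[\,\cdot\,]_{r_l}\leq3\ve_p$. Hence they converge uniformly on $B_{R_i}$, with values in $B_{3R_i}$. Since $S_i^{-1}(B_{i+1})\sub B_{R_i}$, the maps $\phi_l^{\sigma_i}$ converge uniformly on $B_{i+1}$, and uniformly in $x$.

Taking $i$ even and odd, we find that both $\phi_l$ and $\phi_l^{-1}$ converge in $\cO$. So the limit of the $\phi_l$ is an automorphism, and it lies in the closed subgroup $H$. It equals $f$ because $\phi_l\equiv_{J_l}f$.
\end{proof}

\begin{prop}\label{capture}
We have $\Psi(H)\sub\ch$, and $\Psi\colon H\to\ch$ is continuous.
\end{prop}
\begin{proof}
Let $f$ range through a compact set $\cK\sub H$. All limits and bounds are uniform in $f$.

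\emph{The fresh guesses converge.} We have $P_l'Y(f)\to Y(f)$ in $\cO$. For $v=Y(f)$, equation (\ref{ode}) has the solutions $t\mapsto(\delta_tf)(z)$. By continuous dependence of solutions on the equation and Lemma~\ref{approx}, we obtain $\xi_l\to f$ in $H$. Also note that $\|P_{l-1}Y(f)\|_1\leq l$ for large $l$.

Now let $S$ belong to a fixed compact subset of $H$, and fix $R\geq1$. For large $l$, we have $\xi_l^{\pm1}S(B_{4R})\sub B_l$. If $S$ is one of the maps listed in (J2), it follows that the map $u$ from (\ref{chi}) satisfies $\|u\|_{4R}\leq K_l$. Hence
\begin{equation}\label{pass}
q_r(u-P_l'u)\leq1\quad\mbox{for all $r\leq R$ and all large $l$.}
\end{equation}

\emph{The frames are relatively compact.} Suppose that $\cS_0,\ldots,\cS_i$ are relatively compact. Consider a time $k$ admitted in $\cS_{i+1}$. Then $S_i\in\cS_i$, and $R_i$ is bounded. If $i\geq1$, then $S_{i+1}$ is built from maps $N_l$ with $l>k_0$ and $l\geq i$, and $S_i=S_i(k_0)$ by Lemma~\ref{const}. So $S_i$ is listed in (J2) for these $l$. This is also true of $S_0=\id$.

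By (\ref{pass}), $N_l=\xi_l^{\sigma_i}S_i$ if $l$ is large. For each of the finitely many other $l$, the map $N_l$ depends continuously on $(f,S_i,R_i)$. Thus $\cS_{i+1}$ is relatively compact. By induction and Lemma~\ref{compact}, so is the set of all frames.

\emph{The $\phi_l$ converge.} Fix $R\geq c^3$, let $l$ be large, and write $\sigma:=\sigma_l$. The maps $w_l:=(\xi_l^\sigma F_l)^{-1}f^\sigma F_l$ tend to $\id$, and are $(l,R)$-small by (J1). With $u$ and $\lambda$ as in the definition of $\psi_l$,
\[
z_l:=\psi_l^{-1}f^\sigma F_l=(\delta_\lambda u)^{-1}u\,w_l.
\]
If $\rho_l\leq R$, then $\lambda=1$ by (\ref{pass}), and $z_l=w_l$. If $\rho_l>R$, then $u$ is $(l,R/c)$-small by (\ref{pass}) and Lemma~\ref{onestep}\,(a). In both cases, $z_l$ is $(l,R/c^2)$-small. By (\ref{phi}) and \ref{small},
\[
(\phi_l^\sigma F_l)^{-1}f^\sigma F_l=\Lambda_{J_l,l}(P_lY(z_l))^{-1}z_l
\]
is $(l,R/c^3)$-small. As $R$ is arbitrary and the frames are relatively compact, $\phi_l\to f$.

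Using the compactness once more, we get $(\phi_{l-1}^{\sigma_l}F_l)^{-1}f^{\sigma_l}F_l\to\id$. Hence the $x_l$ are uniformly bounded on each ball. Since $x_l\equiv_{J_{l-1}}0$, the series $\sum x_l$ converges in $\cO$, uniformly on $\cK$. So $\Psi$ is continuous on compact subsets of the metrizable space $H$, and thus continuous.
\end{proof}

Thus $\Psi\colon H\to\ch$ is a homeomorphism. Let $\Phi\colon\ch\to H$ be its inverse.

\section{Smoothness and the Lie algebra}

The derivatives of the frames can be enormous. But $F_{l+1}$ was determined from a jet of order $J_l'$, and it only affects coordinates of degree $>J_l$. This delay is what makes the chart smooth.

\begin{prop}\label{smooth}
A curve $f\colon[0,1]\to H$ is smooth if and only if $x:=\Psi\circ f$ is smooth.
\end{prop}
\begin{proof}
Suppose that one of the two curves is smooth. Then both are continuous, and all their Taylor coefficients are smooth in $t$. Fix $m\in\N$. Call a sequence $(w_l)$ of $t$-dependent fields or formal maps \emph{moderate} if there are $r,C,N>0$ such that
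\[
\|w_l(t)\|_r\leq C,\qquad\|\partial_t^aw_l(t)\|_r\leq CM_l^N\quad(1\leq a\leq m)
\]
for all $t$ and all large $l$.

After shrinking $r$, the field part of $w_l$ is as small as we like. By \ref{cauchy} and the Chain Rule, moderateness is therefore preserved by composition, inversion, $Y$, $Z$ and Taylor truncation. By Lemma~\ref{approx}, it is also preserved by $v_l\mapsto\Lambda_{J_l,l}(v_l)$ for $v_l\in\ch_{J_l}$.

By Proposition~\ref{converge} and Lemma~\ref{onestep}\,(a), the maps $\phi_{l-1}$, $\psi_l$, $F_l$ and $F_{l+1}$ are uniformly bounded on $B_1$. By the definition of $M_l$, they form moderate sequences. If $f$ is the smooth curve, put $f_l:=f$. If $x$ is the smooth curve, define $f_l$ by
\[
f_l^{\sigma_l}F_l=\phi_{l-1}^{\sigma_l}F_l\,Z(x_l).
\]
In both cases, $(f_l)$ is moderate and $f_l\equiv_{J_l}f$. So $f$ may be replaced by $f_l$ in (\ref{phi}), and $(\phi_l)$ is moderate.

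It follows that $(x_{l+1})_l$ is moderate in the first case, and $(f_{l+1})_l$ in the second. Let $y$ be the curve not yet known to be smooth. For $J_l<j\leq J_{l+1}$, its homogeneous part $y_{(j)}$ is that of $x_{l+1}$, resp., of $f_{l+1}$. As $M_l^N\leq2^j$ for large $l$ by (J3), there is a constant $A_m$ such that
\[
\|\partial_t^ay_{(j)}(t)\|_1\leq A_m^j\quad\mbox{for all $j$, $t$ and $a\leq m$.}
\]
On the other hand, the continuity of $y$ gives $\|y_{(j)}(t)\|_1\leq C_RR^{-j}$ for every $R$. The interpolation inequality $\|h\|_{C^m}^2\leq C\|h\|_{C^0}\|h\|_{C^{2m}}$ for functions on $[0,1]$ now yields
\[
\|\partial_t^my_{(j)}(t)\|_1^2\leq C\,C_R\,(A_{2m}/R)^j.
\]
Since $m$ and $R$ are arbitrary, $\sum_jy_{(j)}$ converges in $C^\infty([0,1],\cO)$.
\end{proof}

By \ref{curves}, the map $\Phi\colon\ch\to\cO$ is smooth. Note that $\Phi(0)=\id$.

\begin{la}\label{tangent}
The derivative $\Phi'(0)$ is a topological isomorphism of $\ch$ onto $\ch$.
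\end{la}
\begin{proof}
The derivative takes its values in $\ch$ by the definition of $\ch$. It is injective because $\Psi$ induces diffeomorphisms on jets. By the Open Mapping Theorem, it remains to prove surjectivity.

Given $v\in\ch$, apply the construction to $f(t):=Z(tDv)\in\wh H$. Dots denote derivatives at $t=0$, so that $\dot f=v$ coefficientwise. For $t=0$, all automorphisms occurring in Section~\ref{secchart} equal $\id$. Hence $\psi_l=\xi_l^{\sigma_l}F_l$ for small $t$. By Lemma~\ref{approx},
\[
\Lambda_{J,l}'(0)=D^{-1}+Q_{J,l}\quad\mbox{with $\sup\nolimits_{B_l}|Q_{J,l}w|\leq\|w\|_1$.}
\]
The contributions of the frames cancel to first order, and we obtain
\begin{align*}
\dot\xi_l&=P_l'v+Q_{J_l',l}DP_l'v,\\
\dot\phi_l&=\dot\xi_l+P_l(v-\dot\xi_l)+Q_{J_l,l}DP_l(v-\dot\xi_l),\\
\dot x_{l+1}&=\sigma_{l+1}DP_{l+1}(v-\dot\phi_l).
\end{align*}
The operators $T_J$ and $DT_J$ are equicontinuous on $\cO$. So the three sequences are, one after the other, bounded on each ball. Thus $\dot x:=\sum\dot x_l$ is entire, i.e., $\dot x\in\ch$. Comparing jets, we find that $\Phi'(0)\dot x=v$.
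\end{proof}

\noindent{\bf Proof of Theorem B.}
Let $H\sub G$ be the subgroup of elements tangent to the identity at $0$. The group $G_a:=G\cap\Aff(\C^n)$ is a closed, and hence a Lie, subgroup of $\Aff(\C^n)$. If $g\in G$, then $g-g(0)\in G$, and $g'(0)=\lim_{t\to0}\delta_t(g-g(0))\in G$. So the affine part of $g$ lies in $G_a$. By Section~\ref{sechomeo}, the map
\[
G_a\times\ch\to G,\qquad(a,x)\mapsto a\,\Phi(x)
\]
is a homeomorphism. We declare it to be a diffeomorphism.

By Proposition~\ref{smooth}, the smooth curves of this manifold are precisely the curves in $G$ which are smooth in $\cO$. They are stable under products and inverses. By \ref{curves}, $G$ is a Lie group, and smooth maps to $G$ are as described.

In particular, the action on $\C^n$ is smooth. Its derivative at $\id$ is an antihomomorphism from $L(G)$ to the Lie algebra of vector fields. By Lemma~\ref{tangent}, it is a topological isomorphism onto the closed subspace $L(G_a)\oplus\ch\sub\cO$, which therefore equals $\cg$.\Punkt

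\section{Consequences for the classical groups}

\noindent{\bf Proof of Theorem A and Corollary C.}
The three groups satisfy the hypotheses of Theorem B. Velocities of volume-preserving curves are divergence-free, and velocities of symplectic curves are Hamiltonian.

For $n\geq2$, every polynomial vector field on $\C^n$ is a finite sum of complete ones. Every divergence-free polynomial vector field is a finite sum of complete divergence-free ones (see \cite{And}, \cite{AL}, \cite[Section 4.10]{For}). Every polynomial is a sum of multiples of powers of linear forms, and these have complete Hamiltonian vector fields. In each case, $\cg$ therefore contains all polynomial vector fields of the respective kind. Being closed, it contains all entire ones.

A smooth one-parameter subgroup with velocity $v$ is a global flow of $v$. The vector field $z_1^2\partial_1-2z_1z_2\partial_2$ is divergence-free, and Hamiltonian for $\sum dz_{2j-1}\wedge dz_{2j}$. It is not complete. So none of the groups has an exponential function.

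Finally, $\Aff(\C^n)$ is diffeomorphic to the product of ${\rm U}(n)$ and a vector space. By the Anderson--Kadec Theorem \cite{BP}, every separable infinite-dimensional Fr\'echet space is homeomorphic to $\ell^2$. This gives the last assertion.\Punkt

\end{document}
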